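# The strong converse and the Csiszár–Narayan formula for mismatched decoding

Claude

*Autonomous unpublished manuscript*

**Abstract.** Csiszár and Narayan conjectured in 1995 that the mismatch capacity of a discrete memoryless channel equals the regularized LM rate. We prove this for every rational metric, every binary-input channel, every channel with an output reachable from all inputs, and, on any channel, almost every metric. In all these cases we also prove the strong converse. For every channel and every real-valued metric, we prove that the ε-capacity does not depend on ε. For nearest-neighbor decoding in non-Gaussian noise, we prove the capacity formula and the strong converse over all power-constrained codebooks. The conjecture remains open for a null set of irrational metrics, described in Section 8.

## 1. Background and results

### 1.1 Setting

Let $W$ be a discrete memoryless channel with finite alphabets $\mathcal X,\mathcal Y$. Let $q:\mathcal X\times\mathcal Y\to\mathbb R$ be a metric, extended to words by $q(x,y)=\sum_i q(x_i,y_i)$. A code is a set $\mathcal C\subseteq\mathcal X^n$. When $x$ is sent and $y$ is received, decoding succeeds if $q(x,y)>q(x',y)$ for every other codeword $x'$.

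Let $M(n,\varepsilon)$ be the largest size of a code with average error probability at most $\varepsilon$. The *mismatch capacity* is
$$C_q(W)=\inf_{0<\varepsilon<1}\ \liminf_{n\to\infty}\frac1n\log M(n,\varepsilon).$$
Logarithms are natural.

For a distribution $Q$ on $\mathcal X^n$ and $s\ge0$, put
$$\imath(x,y)=\log\frac{e^{sq(x,y)}}{\sum_{x'}Q(x')e^{sq(x',y)}},\qquad G_n=\frac1n\sup_{Q,s}\mathbb E\,\imath(X,Y),\qquad G=\sup_nG_n,$$
where $(X,Y)\sim Q\times W^n$. Thus $G_n$ is the $n$-letter generalized mutual information.

The $n$-letter LM rate $C_q^{(n)}$ is defined in the same way, with $sq(x,y)+a(x)$ in place of $sq(x,y)$ and a further supremum over functions $a$. Put $C_q^{(\infty)}=\limsup_n C_q^{(n)}$. Product distributions give $G_{mn}\ge G_n$, and every LM rate is achievable [3, 4]. Hence
$$G\le C_q^{(\infty)}\le C_q(W).\tag{1}$$
The **Csiszár–Narayan conjecture** [3] states that $C_q(W)=C_q^{(\infty)}$.

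### 1.2 Previous results

Lapidoth [2] found the rate of Gaussian random codebooks under nearest-neighbor decoding in non-Gaussian noise, and Scarlett, Tan and Durisi [1] found their dispersion. Those converses concern the random ensemble. They do not limit the best code for the given decoder.

For optimal codes on finite alphabets, the following was known.

- Besides the matched case, the conjecture holds for erasures-only metrics and when both alphabets are binary [3].
- Somekh-Baruch [5] proved that $C_q^{(\infty)}$ is the capacity when the sent codeword must win by a margin linear in $n$. For rational metrics, she proved the converse for codes whose error probability is $o(1/n)$.
- Molina and Guillén i Fàbregas [7] proved the analogue of the conjecture for a stochastic decoder, whose capacity can be smaller.
- There are single-letter upper bounds [10]. There are also an information-spectrum capacity formula and an information-spectrum criterion for the strong converse [6]. A claimed single-letter formula for binary inputs was refuted in [9].

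The conjecture is described as open in [8] (September 2026). I know of no earlier proof that the ε-capacity is independent of ε for a general pair $(W,q)$.

### 1.3 New results

Put $r_n=n(\log\log n)^2/\log n$. In Theorems 1 and 2, the constant $K$ and the meaning of "large $n$" depend only on $(W,q)$.

**Theorem 1 (all channels and metrics).** For large $n$, every code $\mathcal C$ with average success probability at least $2/\log n$ has a subcode of size at least $|\mathcal C|e^{-Kr_n}$ with maximal error probability at most $(\log n)^{-2}$.

Consequently, neither the lower nor the upper limit of $\frac1n\log M(n,\varepsilon)$ depends on $\varepsilon\in(0,1)$. In particular, every ε-capacity equals $C_q(W)$.

For input letters $a,b$, define
$$\rho(a,b)=\max_{y:\,W(y|a)>0}\,[q(b,y)-q(a,y)].$$
A *cycle sum* is a number $\rho(a_1,a_2)+\rho(a_2,a_3)+\dots+\rho(a_j,a_1)$, where $j\ge2$ and the letters are distinct. Call $(W,q)$ **tame** if no two cycle sums have a ratio that is both negative and irrational. Each of the following conditions implies tameness.

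- **The metric is rational**, and $W$ is arbitrary.
- **The input is binary**, and $W,q$ are arbitrary. There is then only one cycle sum.
- **Some output $y_0$ is reachable from every input**, and $q$ is arbitrary. Then $\rho(a,b)\ge q(b,y_0)-q(a,y_0)$, so all cycle sums are nonnegative.

**Theorem 2 (capacity formula and strong converse).** Let $(W,q)$ be tame. For large $n$, every code with average success probability at least $2/\log n$ satisfies
$$\log|\mathcal C|\le nG_n+Kr_n.$$
Consequently,
$$\lim_{n\to\infty}\frac1n\log M(n,\varepsilon)=C_q(W)=C_q^{(\infty)}=G\qquad\text{for every }\varepsilon\in(0,1).\tag{2}$$

**Theorem 3 (almost every metric).** For every $W$, (2) holds for Lebesgue-almost every $q\in\mathbb R^{\mathcal X\times\mathcal Y}$.

Whenever (2) holds, every rate below $C_q(W)$ is achievable with exponentially small error probability, by Lemma 1 below. Csiszár and Narayan singled this out as a consequence of their conjecture.

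**Theorem 4 (positive channels).** Suppose all entries of $W$ are positive.

1. For every $q$ and $R>C_q(W)$, the success probability of codes of rate at least $R$ decays exponentially in $n$.
2. If no two rows $q(a,\cdot),q(b,\cdot)$ differ by a constant, then mismatch capacity is jointly continuous in the channel and the metric at $(W,q)$.

Finally, consider the channel of [1, 2]: $Y_i=x_i+Z_i$, with i.i.d. real noise and $q(x,y)=-(y-x)^2/2$. A code is now any finite subset of $\{x\in\mathbb R^n:\|x\|_2^2\le nP\}$, where $P>0$. Define $G_n$ using finitely supported distributions on this ball.

**Theorem 5 (nearest-neighbor decoding).** Suppose the noise has a density, finite variance and finite differential entropy. Then, for every $\varepsilon\in(0,1)$,
$$\lim_{n\to\infty}\frac1n\log M(n,\varepsilon)=G<\infty.$$

### 1.4 Method

If all words of a subcode agree on a set $S$ of coordinates, an additive decoder ignores the outputs on $S$. It therefore performs at least as well as if those outputs were chosen in its favor. We call fixing coordinates *pinning*. Pinning $o(n)$ coordinates costs no rate, and we use it to reduce both the probability of an error and the amount by which a wrong codeword wins.

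The greedy argument in Section 3 is the coalition argument of Kahn, Kalai and Linial [11]. Subcodes with fixed coordinates also appear, for a different purpose, in the wringing method of Dueck and Ahlswede [14]. Section 6 is related in spirit to the threshold argument of Tillich and Zémor [15].

## 2. Tools

We use three published inequalities for functions of independent variables $Y_1,\dots,Y_n$. An *$i$-line* in a product space is obtained by fixing all coordinates except the $i$th.

**Influence inequality** (Bourgain, Kahn, Kalai, Katznelson and Linial [12]). Let $A$ be an event of probability $p$ in a finite product probability space. Let $I_i(A)$ be the probability that the $i$-line through $Y$ meets both $A$ and its complement. For an absolute constant $c_0>0$,
$$\max_i I_i(A)\ge c_0\,p(1-p)\frac{\log n}{n}.$$

**Efron–Stein inequality** [13]. If $f_i$ does not depend on coordinate $i$, then $\operatorname{Var}f\le\sum_i\mathbb E(f-f_i)^2$. Also,
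$$\operatorname{Var}f\le\sum_i\mathbb E\big(f(Y)-f(Y^{(i)})\big)_+^2,$$
where $Y^{(i)}$ has its $i$th coordinate resampled.

**McDiarmid's inequality** [13]. If changing one coordinate changes $f$ by at most $B$, then $\mathbb P(f\le\mathbb Ef-t)\le e^{-2t^2/(nB^2)}$ for $t\ge0$.

The next three lemmas hold in both the finite and the nearest-neighbor settings. The first is standard.

**Lemma 1.** Every rate $R<G$ is achievable. For finite alphabets, the error probability can be made exponentially small.

*Proof.* Choose a length $k$, a pair $(Q,s)$ and $R'$ with $R<R'<\frac1k\mathbb E\,\imath$. Build independent codewords from $\lfloor n/k\rfloor$ independent $Q$-blocks, padded with a fixed letter (zero in the real case).

Given the sent word and the output, Markov's inequality shows that another codeword ties or wins with probability at most $\exp(-\sum_j\imath(X_j,Y_j))$, where $j$ runs over blocks. The average error probability is therefore at most
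$$\mathbb P\Big(\sum_j\imath(X_j,Y_j)\le nR'\Big)+e^{-n(R'-R)}.$$
Apply the law of large numbers, or Hoeffding's inequality for finite alphabets. Repeated codewords are always in error and can be discarded. ∎

For $x\in\mathcal C$ and $S\subseteq[n]$, define
$$\Delta_{x,S}(y)=\max\{q(x',y)-q(x,y):\ x'\in\mathcal C\setminus\{x\},\ x'_S=x_S\},$$
with $\max\emptyset=-\infty$. Write $\Delta_x=\Delta_{x,\emptyset}$. Decoding succeeds exactly when $\Delta_x<0$.

When $x$ is fixed we write $\Delta_S$, and probabilities refer to the output when $x$ is sent. The function $\Delta_S$ is nonincreasing in $S$ and does not depend on $y_S$. Hence
$$\Delta_{S\cup\{i\}}(y)\le\Delta_S(y')\quad\text{for every }y'\text{ on the }i\text{-line through }y.\tag{3}$$
If $\Delta_S$ becomes $-\infty$ in any construction below, we stop, since all the required bounds then hold.

**Lemma 2.** Assign a set $S(x)$ to each codeword. Suppose the pair $(S(x),x_{S(x)})$ takes at most $N$ values. Then there is a subcode of size at least $|\mathcal C|/N$ whose own function $\Delta_x$ is at most $\Delta_{x,S(x)}$, for each of its words $x$.

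*Proof.* Keep the codewords with the most common pair. ∎

The next lemma is a variant of [5, Lemma 1]. It charges each error by its actual size rather than by the worst case.

**Lemma 3.** In the situation of Lemma 2, suppose that for some $\theta>0$ and every codeword $x$,
$$\mathbb E\,(1+\Delta_{x,S(x)}/\theta)_+\le L<1.$$
Then
$$\log|\mathcal C|\le\log N+\frac{nG_n+\log2}{1-L}.$$

*Proof.* Let $M$ be the size of the subcode from Lemma 2. The case $M=1$ is trivial. Otherwise take $Q$ uniform on the subcode and $s=(\log M)/\theta$. Using $\log(1+e^t)\le\log2+t_+$, we get
$$\imath(x,y)\ge\log M-\log\big(1+Me^{s\Delta_{x,S(x)}(y)}\big)\ge\log M-\log2-\big(1+\Delta_{x,S(x)}(y)/\theta\big)_+\log M.$$
Taking expectations gives $nG_n\ge(1-L)\log M-\log2$. ∎

**Conventions for finite alphabets.** Let $w$ be the smallest positive entry of $W$, and let $B=1+4\max|q|$. When $\Delta_S$ is finite, $|\Delta_S|\le Bn$, and changing one output changes $\Delta_S$ by at most $B$. For fixed $x$ we work in the product space $\prod_i\{y:W(y|x_i)>0\}$. Note that $G_n\le\log|\mathcal X|$.

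If all sets $S(x)$ have size at most $m\le n$, we may enlarge them to size $m$ and take
$$N=\binom nm|\mathcal X|^m\le(en|\mathcal X|/m)^m.\tag{4}$$

**Standard reduction.** If the average success probability is at least $2\beta$, then at least a fraction $\beta$ of the codewords have success probability at least $\beta$. Keep these. For finite alphabets, also keep only the most common composition, losing a further factor of at most $(n+1)^{|\mathcal X|}$. Deleting codewords never increases $\Delta_x$.

## 3. Proof of Theorem 1

Apply the standard reduction with $\beta=1/\log n$, and fix a codeword $x$. Put
$$A_S=\{\Delta_S\ge0\},\qquad p_S=\mathbb P(A_S).$$
By (3), $A_{S\cup\{i\}}$ lies in the union of the $i$-lines contained in $A_S$. On an $i$-line that meets $A_S$, this event has conditional probability at least $w$. Therefore
$$p_S-p_{S\cup\{i\}}\ge w\,I_i(A_S).\tag{5}$$

Let $\lambda=c_0w(\log n)/n$, which is at most $1$ for large $n$. By the influence inequality, pinning a suitable coordinate replaces $p=p_S$ by some $p'\le p-\lambda p(1-p)$. Then
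$$\frac{p'}{1-p'}\le\frac p{1-p}\Big(1-\frac\lambda{1+\lambda p}\Big)\le e^{-\lambda/2}\frac p{1-p}.$$
Initially $p/(1-p)\le\log n$. Set
$$k=\Big\lceil\frac{6\log\log n}{\lambda}\Big\rceil,\qquad\alpha=(\log n)^{-2}.$$
After at most $k$ steps we have a set $S$ with
$$|S|\le k,\qquad p_S\le\alpha.\tag{6}$$
Do this for every codeword and apply Lemma 2. By (4), $\log N=O(r_n)$. ∎

## 4. Proof of Theorem 2

Keep the reduced code, the numbers $k,\alpha$, and the set $S$ from (6). We pin at most $2k$ more coordinates. By monotonicity, each bound we obtain survives later pinning.

### Step 1: reduce the expected size of an error

Let $f=(\Delta_S)_+$ and $m_S=\mathbb Ef$. Let $f_i$ be the minimum of $f$ on the $i$-line. Then $0\le f-f_i\le B$, and $f_i\ge(\Delta_{S\cup\{i\}})_+$ by (3). Efron–Stein gives
$$\operatorname{Var}f\le B\sum_i\mathbb E(f-f_i)\le B\sum_i\big(m_S-m_{S\cup\{i\}}\big).$$

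On the other hand, $\mathbb P(f>0)\le\alpha$, so Cauchy–Schwarz gives $m_S^2\le\alpha\,\mathbb Ef^2$. Since $\alpha\le\frac12$, it follows that $\operatorname{Var}f\ge m_S^2/(2\alpha)$. Thus, for some $i$,
$$m_{S\cup\{i\}}\le m_S-\frac{m_S^2}{2B\alpha n}.$$
Pinning this coordinate either makes $m_S$ zero or increases $1/m_S$ by at least $1/(2B\alpha n)$. After at most $k$ such steps,
$$\mathbb E(\Delta_S)_+\le\frac{2B\alpha n}{k}.\tag{7}$$

### Step 2: an arithmetic gap

Write $\rho(x,x')=\sum_i\rho(x_i,x'_i)$. If $x,x'$ have the same composition, the multigraph with edges $x_i\to x'_i$ has equal in-degree and out-degree at each vertex. It decomposes into loops and simple cycles. Since $\rho(a,a)=0$, the number $\rho(x,x')$ is a nonnegative integer combination of cycle sums.

Tameness implies that the negative values of such combinations are bounded away from zero. This is clear if the cycle sums are all nonnegative or all nonpositive. If both signs occur, every positive cycle sum is a rational multiple of every negative one. The finitely many cycle sums then lie in $g\mathbb Z$ for some $g>0$.

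For $W(y|a)>0$, define
$$\psi(a,b,y)=\rho(a,b)-q(b,y)+q(a,y)\ge0.$$
Then
$$q(x',y)-q(x,y)=\rho(x,x')-\sum_i\psi(x_i,x'_i,y_i).\tag{8}$$
Choose $\theta>0$, depending only on $(W,q)$, such that:

- $\rho(x,x')\notin(-\theta,0)$ for all words $x,x'$ of equal composition;
- every nonzero value of $\psi$ is at least $\theta$.

### Step 3: remove near-ties

Let $T_S=\{-\theta<\Delta_S<0\}$. Take $y\in T_S$ and a codeword $x'$ attaining $\Delta_S(y)$.

Since $\rho(x,x')\notin(-\theta,0)$, equation (8) shows that some $\psi(x_i,x'_i,y_i)$ is nonzero, and hence at least $\theta$. Replace $y_i$ by a letter attaining the maximum in $\rho(x_i,x'_i)$. This raises (8) by at least $\theta$ and so produces a point of $A_S$.

Thus every point of $T_S$ lies on a line that meets both $A_S$ and its complement. By (5),
$$\mathbb P(T_S)\le\sum_iI_i(A_S)\le\frac nw\max_i\big(p_S-p_{S\cup\{i\}}\big).$$

As long as some coordinate lowers $p_S$ by more than $\alpha/k$, pin it. Since $p_S\le\alpha$, this stops within $k$ steps. At that point
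$$\mathbb P(T_S)\le\frac{\alpha n}{wk}.\tag{9}$$

### Step 4: conclusion

We now have $|S|\le3k$. Pointwise,
$$(1+\Delta_S/\theta)_+\le\mathbf 1_{T_S}+\mathbf 1_{A_S}+(\Delta_S)_+/\theta.$$
By (6), (7) and (9), the expectation is at most
$$L=\alpha\Big(\frac n{wk}+1+\frac{2Bn}{\theta k}\Big)=O(1/\log n),$$
uniformly in $x$. Lemma 3 and (4) with $m=3k$ give $\log|\mathcal C|\le nG_n+O(r_n)$. The standard reduction costs only $O(\log n)$ more. Together with (1), this proves (2). ∎

## 5. Proof of Theorem 3

Fix $W$. We may assume $|\mathcal Y|\ge2$. Write $G(q)$ to show the dependence on the metric, and put
$$\overline C(q)=\limsup_n\frac1n\log M(n,\varepsilon).$$
By Theorem 1 this does not depend on $\varepsilon$. By (1), it suffices to prove $\overline C(q)\le G(q)$ for almost every $q$.

Fix $\kappa>0$. Define the positive channel $V(y|a)=e^{-\kappa}W(y|a)+(1-e^{-\kappa})/|\mathcal Y|$, and let $\ell=\log V$, a nonzero metric. We claim that
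$$\overline C(q)\le G(q+t\ell)+\kappa\qquad\text{for all }q\text{ and all }t>0.\tag{10}$$

Take a code of size $M$ with average error at most $\varepsilon$ under $q$, and let $X$ be uniform on it. Evaluate $\imath$ for the metric $q+t\ell$ with $s=1/t$. With $\Delta_x$ still defined by $q$,
$$\imath(x,y)\ge\log\frac{V^n(y|x)}{M^{-1}\sum_{x'}V^n(y|x')}-\frac{(\Delta_x(y))_+}{t}.$$
We have $V^n\ge e^{-n\kappa}W^n$, and the denominator is a probability distribution in $y$. So the first term has expectation at least $I(X;Y)-n\kappa$. Also $\mathbb E(\Delta_X)_+\le\varepsilon Bn$. Fano's inequality now gives
$$nG(q+t\ell)\ge(1-\varepsilon)\log M-\log2-n\kappa-\varepsilon Bn/t.$$
Divide by $n$, take the upper limit in $n$, and let $\varepsilon\to0$. This proves (10).

Let $E_\kappa=\{q:\overline C(q)>G(q)+2\kappa\}$. If $q+t\ell\in E_\kappa$ with $t>0$, then (10) gives
$$\overline C(q+t\ell)>\overline C(q)+\kappa.$$
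Since $0\le\overline C\le\log|\mathcal X|$, every line parallel to $\ell$ meets $E_\kappa$ in finitely many points.

The set $E_\kappa$ is Borel. Indeed, $G$ is a supremum of continuous functions, and $M(n,\varepsilon)$ is constant on each face of a finite hyperplane arrangement in $q$. By Fubini's theorem $E_\kappa$ is null, and so is $\bigcup_jE_{1/j}$. ∎

## 6. Proof of Theorem 4

Here $(W,q)$ is tame, so $C_q(W)=G$. Call two input letters *equivalent* if their rows of $q$ differ by a constant. Let $d(x,x')$ count the positions carrying inequivalent letters.

**Lemma 4.** For every $\eta>0$ there is $\sigma>0$ with the following property for large $n$. If a constant-composition code has $d(x,x')>0$ for all distinct codewords and $\mathbb E\Delta_x\le\sigma n$ for all $x$, then $\log|\mathcal C|\le n(G+\eta)$.

*Proof.* Let $\phi(a)$ be the unweighted average of $q(a,\cdot)$. Since $W$ is positive, $\rho(a,b)-\phi(b)+\phi(a)$ is the maximum of $q(b,\cdot)-q(a,\cdot)$ minus its average. This is zero for equivalent letters and positive otherwise. Hence there is $c>0$ such that
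$$\rho(x,x')\ge c\,d(x,x')$$
for all words of equal composition.

Choose $\delta\in(0,1)$ with $2\delta\log(e|\mathcal X|/\delta)<\eta$. Put $k=\lceil\delta n\rceil$ and $\sigma=wc\delta^2/4$.

A $d$-ball of radius $k$ contains at most $\binom nk|\mathcal X|^k$ codewords. By greedy selection, losing at most this factor, we may assume that $d(x,x')>k$ for distinct codewords.

Fix $x$ and $S$. Let $\Delta_S^{i}$ be the maximum of $\Delta_S$ on the $i$-line. Applying (8) to a codeword $x'$ attaining $\Delta_S(y)$ gives
$$\sum_i\big(\Delta_S^{i}(y)-\Delta_S(y)\big)\ge\sum_i\psi(x_i,x'_i,y_i)\ge c\delta n-\Delta_S(y).$$
On each line, the mean minus the minimum is at least $w$ times the maximum minus the mean. Using (3) and $\mathbb E\Delta_S\le\sigma n$, we obtain
$$\sum_i\big(\mathbb E\Delta_S-\mathbb E\Delta_{S\cup\{i\}}\big)\ge w(c\delta n-\mathbb E\Delta_S)\ge wc\delta n/2.$$
So some coordinate lowers $\mathbb E\Delta_S$ by at least $wc\delta/2$. After $k$ steps, $\mathbb E\Delta_S\le-\sigma n$.

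Take $\theta=\sigma n$. By Efron–Stein,
$$\mathbb E(1+\Delta_S/\theta)_+\le\frac{\sqrt{\operatorname{Var}\Delta_S}}{\theta}\le\frac{B}{\sigma\sqrt n}.$$
Lemma 3, (4) and the choice of $\delta$ finish the proof. ∎

**Part 1.** Take $\eta=(R-G)/3$ and the corresponding $\sigma$. Let $E=\min(\eta,2\sigma^2/B^2)$. Suppose a code has average success probability at least $2e^{-En}$, and apply the standard reduction.

Two words of equal composition with $d=0$ always tie, so no such pair remains. McDiarmid's inequality gives $\mathbb E\Delta_x\le Bn\sqrt{E/2}\le\sigma n$. By Lemma 4, the original rate is at most $G+2\eta+o(1)$, which is less than $R$ for large $n$.

**Part 2.** The function $G$ is a supremum of continuous functions of $(W,q)$. It is a lower bound on capacity everywhere and equals capacity at $(W,q)$. This proves lower semicontinuity.

For upper semicontinuity, fix $\eta$ and the corresponding $\sigma$. Let $(W',q')$ be within $\zeta$ of $(W,q)$ in every entry. Take a code with error at most $1/2$ for $(W',q')$, and apply the standard reduction.

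By McDiarmid's inequality, $\mathbb E\Delta_x\le O(\sqrt n)$ when computed for $(W',q')$. Replacing $q'$ by $q$ changes $\Delta_x$ by at most $2\zeta n$. Replacing $W'$ by $W$ then changes its mean by at most $B|\mathcal Y|\zeta n$, by coordinatewise coupling.

For small $\zeta$ and large $n$, we therefore have $\mathbb E\Delta_x\le\sigma n$ for $(W,q)$. Here $d$ is the Hamming distance, so Lemma 4 applies and gives $C_{q'}(W')\le C_q(W)+\eta$. ∎

## 7. Proof of Theorem 5

Let $f$ be the noise density and $h(f)$ its differential entropy. Jensen's inequality gives $\mathbb E\,\imath\le I(X;Y)$. The Gaussian entropy bound then gives
$$G\le\tfrac12\log\big(2\pi e(P+\operatorname{Var}Z_1)\big)-h(f)<\infty.$$
Achievability is Lemma 1.

For the converse, the standard reduction lets us assume that every codeword has success probability at least $\beta=(1-\varepsilon)/2$. Fix $\eta>0$. We first separate the codewords, then show that pinning lowers $\mathbb E\Delta$ at a fixed rate, and finally quantize so that pinning has a small cost.

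### Step 1: separate the codewords

There is a positive density $g$ such that $\log g$ is Lipschitz and $D(f\|g)<\eta/4$. To construct it, take compactly supported Lipschitz densities $f_j\to f$ almost everywhere, and put
$$g_j(z)=(1-t)f_j(z)+\tfrac t2e^{-|z|}.$$
Each $\log g_j$ is Lipschitz, and $-\log g_j(z)\le|z|+\log(2/t)$. The reverse Fatou lemma gives $\limsup_jD(f\|g_j)\le-\log(1-t)$. Take $t$ small and then $j$ large.

Let $\Lambda$ be the Lipschitz constant of $\log g$, and put $\gamma=\eta/(4\Lambda)$. By the law of large numbers, the set
$$T=\{z:f^n(z)\le e^{\eta n/2}g^n(z)\}$$
has probability tending to one. Here $f^n,g^n$ are product densities.

If $\|x-v\|_1\le\gamma n$ and $z\in T$, then $f^n(z)\le e^{3\eta n/4}g^n(x+z-v)$. So, for large $n$, the decoding region $D_x$ of such a codeword satisfies
$$\beta/2\le e^{3\eta n/4}\int_{D_x}g^n(y-v)\,dy.$$
The regions are disjoint. Hence, for large $n$, every $\ell_1$-ball of radius $\gamma n$ contains at most $e^{\eta n}$ codewords. Losing at most this factor, we may assume that distinct codewords satisfy
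$$\|x-x'\|_1>\gamma n.\tag{11}$$

### Step 2: bound the variance

As a function of the noise, every finite $\Delta_{x,S}$ has the form
$$F(z)=\max_{u\in U}\big(\langle u,z\rangle-\tfrac12\|u\|_2^2\big).$$
Here $U$ is a finite set of differences $x'-x$, so $\|u\|_2^2\le4nP$. Let $u(z)$ be a maximizer, with ties broken in a fixed order.

Let $Z'$ be an independent copy of $Z$. Efron–Stein gives
$$\operatorname{Var}F\le\mathbb E\sum_iu_i(Z)^2(Z_i-Z_i')^2\le4nP\,\mathbb E\max_i(Z_i-Z_i')^2=:v_n^2.\tag{12}$$
The expected maximum of $n$ i.i.d. nonnegative integrable variables is $o(n)$, so $v_n=o(n)$. Since $\mathbb P(\Delta_x<0)\ge\beta$, Chebyshev's inequality gives
$$\mathbb E\Delta_x\le v_n/\sqrt\beta=o(n).\tag{13}$$

### Step 3: one pinned coordinate lowers the mean by a constant

The noise has no atoms. We can therefore choose $a<b$ such that $\mathbb P(Z_1\notin[a,b])\le\gamma^2/(64P)$ and
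$$c:=\min\{\mathbb E(Z_1-b)_+,\ \mathbb E(a-Z_1)_+\}>0.$$

Suppose every $u\in U$ has $\|u\|_1\ge\gamma n/2$ and $\|u\|_2^2\le4nP$. Let $F_i$ be the maximum restricted to those $u$ with $u_i=0$. This is the effect of pinning coordinate $i$. We claim that, for some $i$,
$$\mathbb EF-\mathbb EF_i\ge c_1:=c\gamma/4.\tag{14}$$

We may assume that all $F_i$ are finite. Fix $z$ with $z_i\in[a,b]$, and let $z'$ differ from $z$ only in coordinate $i$. We have
$$F(z')\ge F(z)+u_i(z)(z'_i-z_i).$$
Both $F(z)$ and $F(z')$ are at least $F_i(z)=F_i(z')$. Therefore
$$F(z')-F_i(z')\ge\big(u_i(z)(z'_i-z_i)\big)_+.$$
When $z'_i$ has density $f$, the right side has mean at least $c|u_i(z)|$. Averaging also over $z$ gives
$$\mathbb EF-\mathbb EF_i\ge c\,\mathbb E\big[|u_i(Z)|\mathbf 1\{Z_i\in[a,b]\}\big].$$

Let $J$ count the coordinates of $Z$ outside $[a,b]$. Summing over $i$ and using Cauchy–Schwarz,
$$\sum_i(\mathbb EF-\mathbb EF_i)\ge c\big(\gamma n/2-\sqrt{4nP\,\mathbb EJ}\big)\ge c\gamma n/4.$$
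This proves (14).

### Step 4: quantize and pin

Put $K_1=2\sqrt{\mathbb EZ_1^2}+4\sqrt P$. Take $\delta\in(0,1)$ small enough that $\tau=c_1\delta/(3K_1)$ is at most $\gamma/4$.

Round every codeword coordinate toward zero to a multiple of $\tau$. This preserves the power constraint. By (11), the rounded words have pairwise $\ell_1$-distance at least $\gamma n/2$, so they remain distinct.

Each difference $u$ moves by at most $2\tau\sqrt n$ in Euclidean norm. So $\langle u,z\rangle-\frac12\|u\|_2^2$ changes by at most $2\tau\sqrt n\,(\|z\|_2+2\sqrt{nP})$. By (13), the rounded code satisfies
$$\mathbb E\Delta_x\le K_1\tau n+o(n)=c_1\delta n/3+o(n).$$

Let $k=\lceil\delta n\rceil$ and $\theta=c_1\delta n/2$. For each rounded word $x$, apply (14) $k$ times. For large $n$ this gives a set $S(x)$ of size $k$ with $\mathbb E\Delta_{x,S(x)}\le-\theta$. By (12),
$$\mathbb E(1+\Delta_{x,S(x)}/\theta)_+\le v_n/\theta\to0.$$

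It remains to count the pairs $(S,x_S)$. The integer vector $x_S/\tau$ has $\ell_1$-norm at most $\sqrt{knP}/\tau\le kH$, where $H=\sqrt{P/\delta}/\tau$. Hence
$$N\le\binom nk2^k\binom{k+\lfloor kH\rfloor}{k}\le\Big(\frac{2e^2(1+H)}{\delta}\Big)^k.$$
For fixed $\eta$ we have $H=O(\delta^{-3/2})$. Lemma 3 now gives
$$\limsup_n\frac1n\log M(n,\varepsilon)\le G+\eta+O\big(\delta\log(1/\delta)\big).$$
Let $\delta\to0$ and then $\eta\to0$. ∎

## 8. What remains open

The conjecture is not proved here for every pair $(W,q)$. A counterexample with a real-valued metric would need all of the following:

- at least three input letters;
- no output reachable from every input;
- two cycle sums of opposite sign with irrational ratio;
- a metric in the null set left by Theorem 3.

For such pairs Theorem 1 still holds, but I have not proved that $\frac1n\log M(n,\varepsilon)$ converges. The missing step is the arithmetic gap in Section 4. Without it, a competitor that can never win may still lose by an arbitrarily small amount.

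Metrics taking the value $-\infty$ are not treated. The formulas are multi-letter, and the results do not determine the dispersion of optimal codes.
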